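\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=27mm]{geometry}
\usepackage{hyperref}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\by}{\mathbf y}
\newcommand{\ff}{\mathfrak f}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fD}{\mathfrak D}
\newcommand{\cE}{\mathcal E}
\newcommand{\ev}[1]{\langle #1\rangle}
\newcommand{\kb}[2]{|#1\rangle\langle #2|}
\newcommand{\ps}[1]{[\![#1]\!]}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\av}{av}

\begin{document}
\title{Bogoliubov's depletion law and the lifetime of the condensate\\ for an expanding one-dimensional Bose gas}
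\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the expansion of a condensate of $N$ bosons on the line, with repulsive contact interaction in the mean-field scaling. For every Schwartz condensate and every coupling constant, we prove that the number of particles outside the condensate is asymptotic to $\fd\sqrt t$ in the whole range $1\ll t\ll N^2$, with an explicit constant $\fd>0$ given by Bogoliubov theory. Complete condensation persists up to time $T_N$ if and only if $T_N=o(N^2)$. The density, in contrast, follows the cubic nonlinear Schr\"odinger equation for all times.
\end{abstract}

\section{Introduction}

A cold Bose gas is usually observed by opening its trap and letting the cloud expand. Mean-field theory assigns a single wave function to the atoms of the cloud. Bogoliubov's theory \cite{Bog} describes those that are scattered out of it, the quantum depletion. In three dimensions the expansion switches the interaction off so quickly that the depletion stays bounded, and both theories remain accurate forever \cite{DL,NRS}.

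A gas expanding along a waveguide should behave differently. In one dimension dilution makes a gas more strongly coupled \cite{LL}, and physicists predict that the cloud eventually crosses over to the regime of impenetrable bosons \cite{OS,JPGB}. One then wants to know how long the condensate lives, how fast it is depleted, and for how long Bogoliubov theory describes this process.

We answer these questions for the Lieb--Liniger gas, starting from the $N$-body Schr\"odinger equation. Complete condensation lasts for times of order $N^2$, and Bogoliubov theory gives the exact leading order of the depletion on all shorter time scales $t\gg1$.

\subsection{Mathematical setting}

Fix $g>0$ and let $N\ge3$. We consider $\psi_{N,t}=e^{-itH_N}\psi_{N,0}$ for $t\geq0$, where
\begin{equation}
H_N=-\sum_{j=1}^N\partial_{x_j}^2+\frac g{N-1}\sum_{i<j}\delta(x_i-x_j)
\end{equation}
is defined by its quadratic form on the symmetric functions in $H^1(\R^N)$. The corresponding mean-field equation is
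\begin{equation}\label{NLS}
i\partial_t\varphi_t=-\varphi_t''+g|\varphi_t|^2\varphi_t .
\end{equation}
Throughout, $\varphi_0$ is an arbitrary Schwartz function with $\|\varphi_0\|_2=1$. Let $\gamma_{N,t}$ be the one-particle density matrix of the normalized state $\psi_{N,t}$, with trace one. The expected number of particles outside the condensate is
\[
\mathcal N_N(t)=N\big(1-(\varphi_t,\gamma_{N,t}\varphi_t)\big).
\]
We assume that, with $q_0=1-\kb{\varphi_0}{\varphi_0}$ and $C_0$ independent of $N$,
\begin{equation}\label{data}
N\Tr\big[(1-\partial_x^2+x^2)\,q_0\gamma_{N,0}q_0\big]\le C_0 .
\end{equation}
The pure condensate $\psi_{N,0}=\varphi_0^{\otimes N}$ satisfies this with $C_0=0$.

It is convenient to follow the expanding cloud. Put $s=1+t$ and define $w_s$ and $\Psi_s$ by
\[
\varphi_t=\mathcal T_sw_s,\qquad \psi_{N,t}=\mathcal T_s^{\otimes N}\Psi_s,\qquad (\mathcal T_sf)(x)=s^{-1/2}e^{ix^2/4s}f(x/s).
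\]
With $P=-i\partial_y$ and $\rho_s=|w_s|^2$, the equations become
\begin{gather}
i\partial_sw_s=(s^{-2}P^2+gs^{-1}\rho_s)w_s,\label{w}\\
i\partial_s\Psi_s=H(s)\Psi_s,\qquad H(s)=\frac1{s^2}\sum_jP_j^2+\frac g{s(N-1)}\sum_{i<j}\delta(y_i-y_j).\label{Psi}
\end{gather}
By a theorem of Deift and Zhou \cite{DZ}, recalled in Proposition \ref{prop:DZ}, $\rho_s$ converges as $s\to\infty$. The limit $\rho_\infty$ is the asymptotic velocity distribution of \eqref{NLS}.

\subsection{Symplectic Bogoliubov dynamics}

Let us first describe what Bogoliubov theory predicts. Freeze the condensate at a point $y$, remove its phase, and set $r=g\rho_\infty(y)$. The test functions of the excitation field then evolve by
\begin{equation}\label{symp}
i\tau\partial_\tau\ff_\tau=\tau^{-1}P^2\ff_\tau+r(\ff_\tau-\overline{\ff_\tau}).
\end{equation}
In the variable $z=k^2/\tau$, the Fourier mode $k$ obeys the Coulomb wave equation
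\begin{equation}\label{ode}
u''(z)+\Big(1+\frac{2r}z\Big)u(z)=0,\qquad z>0 .
\end{equation}
Let $u_r$ be the outgoing solution, denoted $H_0^+(-r,z)$ in \cite[\S\S33.2, 33.11]{NIST}. It satisfies
\begin{equation}\label{out}
|u_r(z)|=1+O(z^{-1}),\qquad u_r'(z)=iu_r(z)+O(z^{-1})\qquad (z\to\infty).
\end{equation}
A mode that starts in the vacuum contains $n_r(k^2/\tau)$ particles at time $\tau$, where
\[
n_r(z)=\tfrac14|u_r'(z)-iu_r(z)|^2 .
\]
Summing over phase space predicts $\fd\sqrt t$ excitations at time $t$, with
\begin{equation}\label{const}
\fd=\frac1{2\pi}\int_\R\int_\R n_{g\rho_\infty(y)}(k^2)\,dk\,dy .
\end{equation}

\subsection{Many-body dynamics}

Our first result gives this order of growth as an upper bound, for all particle numbers and all times.

\begin{theorem}[Bound on the depletion]\label{thm:upper}
Assume \eqref{data}. There is a constant $C$, depending only on $g$, $\varphi_0$ and $C_0$, such that
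\[
\mathcal N_N(t)\le C\sqrt{1+t}\qquad\text{for all }N\ge3,\ t\ge0 .
\]
\end{theorem}

Our main result is that the prediction \eqref{const} is exact as long as the depleted fraction tends to zero.

\begin{theorem}[Bogoliubov's depletion law]\label{thm:law}
Assume \eqref{data}. Then $0<\fd<\infty$, and for every sequence with $t_N\to\infty$ and $t_N/N^2\to0$,
\[
\lim_{N\to\infty}\frac{\mathcal N_N(t_N)}{\sqrt{t_N}}=\lim_{N\to\infty}\frac{N\big(1-\|\gamma_{N,t_N}\|_{\rm op}\big)}{\sqrt{t_N}}=\fd .
\]
\end{theorem}

The second limit shows that no other choice of condensate wave function reduces the depletion at leading order. In the same range of times we also prove that the local excitation fields become Gaussian, with the variance dictated by \eqref{symp}; see Proposition \ref{prop:clt}. The two theorems determine the lifetime of complete condensation.

\begin{corollary}[Lifetime of the condensate]\label{cor}
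Assume \eqref{data} and let $T_N\ge0$. The following are equivalent as $N\to\infty$:
\begin{itemize}
\item[\rm(i)] $T_N/N^2\to0$;
\item[\rm(ii)] $\sup_{0\le t\le T_N}\Tr\big|\gamma_{N,t}-\kb{\varphi_t}{\varphi_t}\big|\to0$;
\item[\rm(iii)] $\inf_{0\le t\le T_N}\|\gamma_{N,t}\|_{\rm op}\to1$.
\end{itemize}
Moreover,
\begin{equation}\label{macro}
\lim_{\kappa\downarrow0}\ \limsup_{N\to\infty}\ \Big|\frac{1-\|\gamma_{N,\kappa N^2}\|_{\rm op}}{\sqrt\kappa}-\fd\Big|=0 .
\end{equation}
\end{corollary}

This loss of coherence is invisible in the macroscopic density profile.

\begin{theorem}[Density profile for all times]\label{thm:density}
Assume \eqref{data}. For every real $\chi\in W^{1,\infty}(\R)$, all $N\geq 3$ and all $t\ge0$,
\[
\Big\|\Big(\frac1N\sum_{j}\chi\Big(\frac{x_j}{1+t}\Big)-\int\chi\Big(\frac x{1+t}\Big)|\varphi_t(x)|^2dx\Big)\psi_{N,t}\Big\|\le\frac{C\|\chi\|_{W^{1,\infty}}}{\sqrt N}.
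\]
\end{theorem}

Equation \eqref{NLS} was derived for shrinking potentials by Adami, Golse and Teta \cite{AGT}, and for the contact interaction by Ammari and Breteaux \cite{AB}. Rosenzweig \cite{Ros} obtained an explicit rate. His bound grows exponentially in $t$ and so reaches times of order $\log N$.

For short-range forces in three dimensions, estimates uniform in time are available for the condensate \cite{DL,CLS}. Nam, Rademacher and Soffer \cite{NRS}, whose work is our starting point, obtained such an estimate for the Bogoliubov approximation; see also \cite{GV,GM}. These results use that the interaction is integrable in time. On the torus, an error linear in $t$ was recently proved for a stationary condensate \cite{BBM}. In all these settings the number of excitations stays bounded.

Here the coefficient $g/s$ in \eqref{Psi} is not integrable, and the number of excitations takes every order of magnitude up to $N$. A Gr\"onwall argument based only on the decay of $\varphi_t$ gives at best a power of $t$ that deteriorates with the size of the data. We know of no earlier determination of the time at which condensation breaks down in this model.

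The proof uses the monotonicity of the pseudo-conformal energy twice. First, we modulate this energy around $w_s$ and show that it controls the kinetic energy of the excitations and the density fluctuations, up to a zero-point energy of order $\sqrt s/N$. This gives Theorem \ref{thm:upper}. Second, a local central limit theorem bounds each positive part of the energy from below by its Bogoliubov value. Monotonicity bounds their sum from above by its Bogoliubov value. Hence each part converges, and Theorem \ref{thm:law} follows without estimates on higher moments.

Several ingredients have precedents. We count excitations as in \cite{Pickl}. Modulated energies for mean-field limits were developed in \cite{Ser,GP}, and Lemma \ref{lem:cell} is a variant of the cell method of \cite{LY}. The linearization of \eqref{w} at a constant, which is \eqref{symp} up to conventions, and the energy relative to a constant were studied by Banica and Vega \cite{BV}. Central limit theorems at fixed time go back to \cite{BKS}.

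Integrability enters only through \cite{DZ}; the Bethe ansatz is not used. We do not prove a norm approximation of $\psi_{N,t}$, and we do not determine the condensate fraction when $t/N^2$ is large.

\bigskip
\noindent{\bf Structure of the paper.} Section \ref{sec:one} treats the one-particle equations. Section \ref{sec:energy} introduces the modulated energy and proves Theorems \ref{thm:upper} and \ref{thm:density}. Section \ref{sec:bog} proves Theorem \ref{thm:law} and Corollary \ref{cor}.

We write $(\cdot,\cdot)$ and $\|\cdot\|_2$ for $L^2(\R)$, and $\ev{\cdot,\cdot}$ and $\|\cdot\|$ for many-particle spaces. Scalar products are antilinear on the left, and $\hat f(k)=\int e^{-iky}f(y)dy$. Constants, including those implicit in $\lesssim$, may depend on $g,\varphi_0,C_0$.

\section{Symplectic Bogoliubov dynamics}\label{sec:one}

\subsection{Properties of the mean-field dynamics}

Equation \eqref{NLS} is globally well posed in the Schwartz class. The following is \cite[Theorem 1.10]{DZ}, applied to the solution $s\mapsto\sqrt{g/2}\,\varphi_{s-1}$ and written in our variables. It requires no smallness.

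\begin{proposition}[Deift--Zhou]\label{prop:DZ}
There is $w_\infty\in L^\infty(\R)$ such that, with $\rho_\infty=|w_\infty|^2$,
\[
\|w_s-e^{-ig\rho_\infty\log s}w_\infty\|_\infty\le Cs^{-1/5}\qquad(s\ge1).
\]
In particular, $M:=\sup_{s\geq 1}\|w_s\|_\infty<\infty$.
\end{proposition}

We need derivative bounds as well.

\begin{lemma}\label{lem:sob}
For all $k\in\mathbb N$ and $\eps>0$ we have $\|w_s\|_{H^k}\le C_{k,\eps}s^\eps$. Moreover, $\rho_s\to\rho_\infty$ in $L^1\cap W^{1,\infty}$, and so $\int\rho_\infty=1$.
\end{lemma}

\begin{proof}
The second claim follows from the first and from
\begin{equation}\label{rhodot}
\partial_s\rho_s=2s^{-2}\Im(\overline w_sP^2w_s).
\end{equation}
In this proof $o(1)$ refers to $s\to\infty$.

\emph{Step 1: a slowly varying approximation.} The energy $s^{-1}\|w_s'\|_2^2+\frac g2\int\rho_s^2$ is nonincreasing, so $\|w_s'\|_2\lesssim s^{1/2}$. Put $s_0=s^{1/8}$. Proposition \ref{prop:DZ} gives, uniformly on $\R$,
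\[
w_s=w_{s_0}\exp\big(-ig\rho_{s_0}\log(s/s_0)\big)+o(1).
\]
On intervals of length $s^{-1/4}$ the oscillation of $w_{s_0}$ is $O(s^{-1/16})$. Hence that of $w_s$ is $o(1)$. Let $v=j_s*w_s$, where $j_s=s^{1/4}j(s^{1/4}\cdot)$ and $j\in C_c^\infty$ is a probability density. The function $s\partial_sj_s$ has mean zero and bounded $L^1$ norm. Therefore \eqref{w} gives
\[
|v|\le M,\qquad\|\partial^mv\|_\infty\lesssim s^{m/4},\qquad\|v-w_s\|_\infty+\|is\partial_sv-g|v|^2v\|_\infty=o(1).
\]

\emph{Step 2: an energy for the linearized equation.} Let $k\ge1$, $\zeta=\partial^kw_s$, $\sigma=2\Re(\overline v\zeta)$ and $T=P^2/s$. Differentiating \eqref{w}, we find
\[
is\partial_s\zeta=T\zeta+g(|v|^2\zeta+\sigma v)+e_1,\qquad s\partial_s\sigma=2\Im(\overline vT\zeta)+e_2,
\]
where
\[
\|e_1\|_2+\|e_2\|_2\lesssim e:=o(1)\|\zeta\|_2+\|w_s\|_{H^{k-1}}^{5/2}\|w_s\|_{H^k}^{1/2}.
\]
Set $A=2gM^2$, $R=(A+T)^{-1}$ and $Q=s^{-1/2}\partial R$. These operators preserve real functions, and $s\partial_sR=TR^2=Q^*Q$. Since $\|R[T,v]\|_{\rm op}\lesssim s^{-1/4}$, the operators $[R,v]$, $[R,v]T$ and $[Q,v]$ have norm $o(1)$. The same holds with $\overline v$ or $|v|^2$ in place of $v$. Using $TR=1-AR$, we obtain
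\begin{align*}
s\partial_s(\zeta,TR\zeta)&=-A\|Q\zeta\|_2^2-2g\int\sigma\Im(\overline vRT\zeta)+O(e\|\zeta\|_2),\\
s\partial_s\,\tfrac g2(\sigma,R\sigma)&=\tfrac g2\|Q\sigma\|_2^2+2g\int\sigma\Im(\overline vRT\zeta)+O(e\|\zeta\|_2).
\end{align*}
We have $\|Q\sigma\|_2\le2M\|Q\zeta\|_2+o(1)\|\zeta\|_2$. Thus $f=(\zeta,TR\zeta)+\frac g2(\sigma,R\sigma)$ satisfies $s\partial_sf\lesssim e\|\zeta\|_2$. The identity $TR=(TR)^2+AQ^*Q$ and the commutator bounds also give
\[
\|\sigma\|_2^2=A(\sigma,R\sigma)+(\sigma,TR\sigma)\lesssim f+o(1)\|\zeta\|_2^2.
\]
Finally, $s\partial_s\|\zeta\|_2^2\lesssim(\|\sigma\|_2+e)\|\zeta\|_2$. For $0<\eps<1$ and all sufficiently large $s$, Young's inequality now yields
\[
s\partial_s\big(f+\eps^2\|\zeta\|_2^2\big)\le C\eps\big(f+\eps^2\|\zeta\|_2^2\big)+C_\eps\|w_s\|_{H^{k-1}}^{10},
\]
with $C$ independent of $\eps$. The claim follows by Gr\"onwall's lemma and induction on $k$.
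\end{proof}

\subsection{Properties of the local Bogoliubov dynamics}

Let $\mathcal C$ be the set of real even functions $\chi$ with $\hat\chi\in C_c^\infty(\R\setminus\{0\})$.

\begin{lemma}\label{lem:ode}
Let $0\le r\le gM^2$, $u=u_r$ and $n=n_r$. Then $|u|\le1$, $|u'|^2\le2+4r/z$, and
\begin{equation}\label{ids}
4n=|u|^2+|u'|^2-2,\qquad -zn'=r\Re(\overline uu'),\qquad zn+\int_z^\infty n=\frac r2(1-|u|^2).
\end{equation}
If $r>0$, then $n\not\equiv0$.

Let $\chi\in\mathcal C$, and let $\ff$ solve \eqref{symp} with $\ff_\tau=e^{i\vartheta}\chi$ at some time $\tau>0$. Then $|\hat\ff_{\tau'}|\le C_{\chi,\tau}|\hat\chi|$ for $0<\tau'\le\tau$, uniformly in $r$, and
\begin{equation}\label{var}
\lim_{\tau'\downarrow0}\|\ff_{\tau'}\|_2^2=\int\hat\chi(k)^2\,\big|u(k^2/\tau)\cos\vartheta-u'(k^2/\tau)\sin\vartheta\big|^2\frac{dk}{2\pi}.
\end{equation}
\end{lemma}

\begin{proof}
The Wronskian $\Im(\overline uu')$ equals one by \eqref{out}, which gives the first identity. The second follows by differentiation. The two sides of the third have the same derivative and vanish at infinity. The third identity implies $|u|\le1$ for $r>0$, and $|u_0|=1$. The quantity $|u|^2+|u'|^2/(1+2r/z)$ is nondecreasing with limit $2$, which bounds $u'$. If $n\equiv0$, then $u''=-u$ and so $r=0$.

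Let $G_1$ and $G_2$ be the Fourier transforms of $\Re\ff_{\tau'}$ and $\Im\ff_{\tau'}$. They are real. As a function of $z=k^2/\tau'$, $G_2$ solves \eqref{ode} with $G_2'=G_1$. Hence $G_1^2+(1+2r/z)G_2^2$ is nonincreasing in $z$, which bounds $\hat\ff_{\tau'}$. The Wronskian $G_1u-G_2u'$ is constant. By \eqref{out}, its squared modulus is $\lim_{z\to\infty}(G_1^2+G_2^2)$. This proves \eqref{var}.
\end{proof}

\section{Modulated energy of the fluctuations}\label{sec:energy}

\subsection{Density fluctuations and excitations}

Fix $s\ge1$ and write $w=w_s$, $\rho=\rho_s$, $p=\kb ww$ and $q=1-p$. The small parameter is
\[
h_s=\sqrt s/N .
\]
Let $\Xi\in H^1(\R^N)$ be symmetric and normalized, and write $\ev O=\ev{\Xi,O\Xi}$. With $\by=(y_2,\dots,y_N)$, put
\[
\Xi=w(y_1)a(\by)+\eta(y_1,\by),\qquad\eta=q_1\Xi,\qquad\mu=\frac1{N-1}\sum_{j\ge2}\delta_{y_j},\qquad\nu=\mu-\rho .
\]
One-particle norms, scalar products and integrals against $\nu$, when applied to $\Xi$ or $\eta$, refer to the variable $y_1$. They are functions of $\by$; for instance, $\|\Xi\|_2^2=|a|^2+\|\eta\|_2^2$. We also regard $\nu=\nu(y_1)$ as a form on $H^1(\R^N)$, and we write $\delta_{12}=\delta(y_1-y_2)$.

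For $\ell>0$ let $U=U_\ell=(2\ell)^{-1}e^{-|\cdot|/\ell}$, so that $U-\ell^2U''=\delta$. Put $\nu_\ell=U*\nu$ and $U^x=U(x-\cdot)$. Then
\begin{equation}\label{dual}
\int f\,d\nu=\int(f\nu_\ell+\ell^2f'\nu_\ell'),\qquad\Big|\int f\,d\nu\Big|\le\|f\|_+\|\nu\|_-,
\end{equation}
where $\|f\|_+^2=\|f\|_2^2+\ell^2\|f'\|_2^2$ and $\|\nu\|_-^2=\|\nu_\ell\|_+^2=\iint U(x-y)\,d\nu(x)d\nu(y)$. Define
\begin{gather*}
\alpha=\|\eta\|^2,\qquad D=s^{-1}\|\partial_1\eta\|^2,\qquad X_\ell=\ev{\|\nu\|_-^2},\qquad B=\int d\by\,a\int\overline\eta w\,d\nu,\\
Y=\ev{q_1q_2\delta_{12}q_1q_2},\qquad Y_\ell=\ev{q_1q_2U_\ell(y_1-y_2)q_1q_2}.
\end{gather*}
The modulated energy is
\begin{equation}
F=D+\frac g2V,\qquad V=\ev{\delta_{12}}-2\ev{\rho(y_1)}+\int\rho^2 .
\end{equation}
By symmetry, $V=\Lambda(\nu)$, where
\begin{equation}\label{Lambda}
\Lambda(\nu)=\int d\by\int\big(|\Xi|^2-\rho\|\Xi\|_2^2\big)d\nu=\int d\by\int\big(2\Re(a\overline\eta w)+|\eta|^2-\rho\|\eta\|_2^2\big)d\nu .
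\end{equation}
Let $\widetilde Y=\ev{q_1\delta_{12}q_1}=\int d\by\int|\eta|^2d\mu$. From \eqref{Lambda} and $p_2\delta_{12}p_2=\rho(y_1)p_2$ we get
\begin{equation}\label{VY}
|V-\widetilde Y|\le2|B|+2M^2\alpha,\qquad|\widetilde Y^{1/2}-Y^{1/2}|\le M\alpha^{1/2}.
\end{equation}
Since $\|w'\|_\infty\lesssim\sqrt s$, \eqref{dual} gives
\begin{equation}\label{Bbound}
|B|\lesssim X_\ell^{1/2}(\alpha+D)^{1/2}\qquad\text{for }\ell\le s^{-1/2}.
\end{equation}

Suppose that $\Theta$ is symmetric in $m$ of its variables. For a one-particle operator $A$, let $\av(A)$ be its mean over these variables and $A_*$ its action on one of them. For $f\perp w$,
\begin{equation}\label{av}
\|\av(A)\Theta\|\le\|A_*\Theta\|,\qquad\|\av(\kb fw)\Theta\|^2\le\|(\kb wf)_*\Theta\|^2+\frac{\|f\|_2^2}m\|\Theta\|^2 .
\end{equation}
The second bound follows from the first and $[\kb wf,\kb fw]\le\|f\|_2^2$. If $(w,Aw)=0$, then writing $A=Aq+\kb{Aw}w$ gives, for $m=N$,
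\begin{equation}\label{av2}
\|\av(A)\Xi\|\le\|A_1\eta\|+\|Aw\|_2(\alpha+N^{-1})^{1/2}.
\end{equation}

\begin{lemma}\label{lem:point}
If $N\ell\ge1$, then for every $x\in\R$,
\[
\ev{\nu_\ell(x)^2+\ell^2\nu_\ell'(x)^2}\lesssim\ev{q_1U^x(y_1)q_1}+\ev{q_1q_2U^x(y_1)U^x(y_2)q_1q_2}+(U*\rho)(x)\Big(\alpha+\frac1{N\ell}\Big).
\]
In particular, $X_\ell\lesssim\alpha+Y_{2\ell}+(N\ell)^{-1}$.
\end{lemma}

\begin{proof}
Both $\nu_\ell(x)$ and $\ell\nu_\ell'(x)$ have the form $\av(\chi-c)$ over the variables $\by$, with $\chi$ real, $|\chi|\le U^x\le(2\ell)^{-1}$ and $c=\int\chi\rho$. Decompose
\[
\chi-c=\kb w{q\chi w}+\kb{q\chi w}w+q\chi q-cq .
\]
For the first two terms use \eqref{av}, together with $|(\chi w,f)|^2\le M^2\int U^x|f|^2$ and $\|\chi w\|_2^2\le(2\ell)^{-1}(U*\rho)(x)$. For the third, expand the square into diagonal and off-diagonal terms. For the fourth use $c^2\le M^2(U*\rho)(x)$. The last claim follows by integration, since $U_\ell*U_\ell\lesssim U_{2\ell}$.
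\end{proof}

\subsection{Coercivity}

The next lemma replaces the contact interaction between excitations by a soft one. It holds at every density, so we never have to exclude clustering.

\begin{lemma}\label{lem:cell}
If $0<\eps\le\frac14$, $h_s\le\eps^2$ and $\ell\ge\eps s^{-1/2}$, then
\[
(1-2\eps)Y_\ell\le Y+\eps D+6\eps\alpha .
\]
\end{lemma}

\begin{proof}
We first show that for all $n$ and all $\kappa>0$, as forms on $H^1(\R^n)$,
\begin{equation}\label{cell}
\kappa\sum_iP_i^2+\sum_{i\ne j}\delta(y_i-y_j)\ge(1-2\eps)\sum_{i\ne j}U_\ell(y_i-y_j)-n\Big(\frac1\ell+\frac1{\kappa\eps^2}\Big).
\end{equation}
On an interval $J$ of length $d$ we have $\|f\|_{L^2(J)}\le\sqrt d\,\inf_J|f|+d\|f'\|_{L^2(J)}$. For any $m$ points $x_j\in J$, the Cauchy--Schwarz inequality then gives
\[
\kappa\int_J|f'|^2+\sum_{j=1}^m|f(x_j)|^2\ge\frac m{d(1+md/\kappa)}\int_J|f|^2 .
\]
Apply this to each variable in turn. It shows that $k$ particles confined to $J$ have energy at least $E_d((k-1)_+)$, where $E_d(x)=x^2/(d+xd^2/\kappa)$ is convex and increasing on $[0,\infty)$.

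Now partition $\R$ into intervals $I$ of length $L$, and restrict to a box of $\R^n$ on which the assignment of particles to intervals is fixed. If $I$ contains $n_I\ge1$ particles, divide it into $b=\lceil\eps n_I\rceil$ equal parts, and restrict again. By Jensen's inequality the energy in $I$ is at least
\[
bE_{L/b}\Big(\frac{n_I}b-1\Big)\ge\frac{(n_I-b)^2}L-\frac{n_I^3}{\kappa b^2}\ge(1-2\eps)\frac{n_I^2}L-n_I\Big(\frac2L+\frac1{\kappa\eps^2}\Big).
\]
Averaging over translations of the partition turns $\sum_In_I^2/L$ into $\sum_{i,j}L^{-2}(L-|y_i-y_j|)_+$. Averaging over $L$ with the probability density $L^2e^{-L/\ell}/(2\ell^3)$ turns this into $\sum_{i,j}U_\ell(y_i-y_j)$, and $2/L$ into $1/\ell$. This proves \eqref{cell}.

For each $S\subset\{1,\dots,N\}$, apply \eqref{cell} to $\prod_{i\in S}q_i\prod_{i\notin S}p_i\,\Xi$ in the variables in $S$. Sum over $S$, divide by $N(N-1)$, and choose $\kappa=(N-1)\eps/s$. The last term of \eqref{cell} contributes at most $(2h_s/\eps+4h_s^2/\eps^3)\alpha\le6\eps\alpha$.
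\end{proof}

\begin{proposition}\label{prop:coer}
There are $\eps_0,C>0$ such that for $0<\eps\le\eps_0$, $h_s\le\eps^2$ and $\ell=\eps s^{-1/2}$,
\begin{gather}
V\ge X_\ell-\frac1{2\ell(N-1)}-C\eps X_\ell^{1/2}(\alpha+D)^{1/2}-C\eps(\alpha+D+Y),\label{sharp}\\
Y\le2V+C(X_\ell+\alpha+D),\label{Ybound}\\
D+X_\ell\le C(F+C\eps\alpha+Ch_s/\eps).\label{coer}
\end{gather}
\end{proposition}

\begin{proof}
Expanding $\|\nu\|_-^2$ and using symmetry gives
\[
X_\ell=\Lambda(\nu_\ell)+\frac{U(0)-\ev{U(y_1-y_2)}}{N-1}\le\Lambda(\nu_\ell)+\frac1{2\ell(N-1)}.
\]
It remains to bound $\Lambda(\nu-\nu_\ell)$ from below, using the last expression in \eqref{Lambda}.

Since $\nu-\nu_\ell=-\ell^2\nu_\ell''$, an integration by parts shows that the term with $a\overline\eta w$ is $O(\eps X_\ell^{1/2}(\alpha+D)^{1/2})$. Put $W=\delta-U=-\ell^2U''$. Then $\|W*\rho\|_\infty\le\ell\|\rho'\|_\infty\lesssim\eps$, so the term with $\rho\|\eta\|_2^2$ is $O(\eps\alpha)$. The term with $|\eta|^2$ equals
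\[
\ev{\eta,\big(W(y_1-y_2)-(W*\rho)(y_1)\big)\eta}=2\Re\ev{p_2\eta,W(y_1-y_2)q_2\eta}+Y-Y_\ell+O(\eps\alpha).
\]
By Lemma \ref{lem:cell}, $Y_\ell\lesssim\alpha+D+Y$ and $Y-Y_\ell\ge-C\eps(\alpha+D+Y)$.

For the cubic term, let $\eta_x=\eta(x,\cdot)$ and let $L_x=\av(p\,\ell U'(x-\cdot)\,q)$ act on the variables $\by$. Integrating by parts in $y_1$ and using the symmetry of $\eta_x$, we get
\[
\ev{p_2\eta,W(y_1-y_2)q_2\eta}=\ell\int dx\,\big(\ev{\partial_x\eta_x,L_x\eta_x}+\ev{L_x^*\eta_x,\partial_x\eta_x}\big).
\]
Since $|\ell U'|=U$, \eqref{av} gives
\[
\int dx\,\big(\|L_x\eta_x\|^2+\|L_x^*\eta_x\|^2\big)\lesssim Y_\ell+\frac\alpha{N\ell}.
\]
As $\ell\|\partial_1\eta\|=\eps D^{1/2}$, the cubic term is $O(\eps(\alpha+D+Y))$. This proves \eqref{sharp}.

The bound \eqref{Ybound} follows from \eqref{VY} and \eqref{Bbound}. Inserting it into \eqref{sharp} gives
\[
V\ge\tfrac12X_\ell-h_s/\eps-C\eps(\alpha+D)
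\]
for small $\eps$, and \eqref{coer} follows.
\end{proof}

\subsection{Evolution of the modulated energy}

Let $A(s)$ be a one-particle operator such that $A$ and $A^*$ are $C^1$ functions of $s$ with values in the bounded operators on $H^1(\R)$. Put
\[
\fD A=\partial_sA+i[s^{-2}P^2+gs^{-1}\rho,A].
\]
Then $\fD p=\fD q=0$, and for every symmetric $\Xi\in H^1$,
\begin{equation}\label{heis}
\frac1N\sum_j\ev{\partial_sA_j+i[H(s),A_j]}=\ev{(\fD A)_1}+\frac{ig}s\ev{[\nu,A_1]}.
\end{equation}
In the rest of this section all quantities refer to $\Xi=\Psi_s$.

\begin{lemma}\label{lem:evol}
The function $\Psi$ belongs to $L^\infty_{\rm loc}([1,\infty);H^1)$ and solves \eqref{Psi} in $H^{-1}$. For $0<\eps\le1$ and $\ell(s)=\eps s^{-1/2}$,
\begin{gather}
s\,\partial_s\alpha=2g\Im B,\label{alphadot}\\
F(s)+\int_1^sD\,\frac{ds'}{s'}\le F(1)+C\int_1^s(\alpha+D+X_\ell)\,\frac{ds'}{s'^{5/4}}.\label{Fdot}
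\end{gather}
\end{lemma}

\begin{proof}
Let $E(s)=s^{-1}\|\partial_1\Psi_s\|^2+\frac g2\ev{\delta_{12}}$. We claim that
\begin{equation}\label{pc}
E(s)+\int_1^s\|\partial_1\Psi_{s'}\|^2\frac{ds'}{s'^2}\le E(1).
\end{equation}
By \eqref{data}, $\Psi_1\in\Sigma:=H^1\cap L^2(|y|^2dy)$. Replace $\delta$ by a smooth, even, nonnegative mollifier in \eqref{Psi} and in $E$. Then \eqref{pc} holds with equality. On bounded time intervals the regularized solutions are bounded in $\Sigma$ and Lipschitz in $H^{-1}$, uniformly in the mollifier. A subsequence therefore converges in $C_{\rm loc}([1,\infty);L^2)$.

The mollifiers converge to $\delta$ in the norm of forms on $H^1$. Hence the limit solves \eqref{Psi}, and it satisfies \eqref{pc} by lower semicontinuity. Its image under $\mathcal T_s^{\otimes N}$ is a weak $H^1$ solution of the equation generated by $H_N$. Such solutions are unique, so the limit is $\Psi_s$.

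Consequently \eqref{heis} is the derivative of $\ev{A_1}$. The choice $A=q$ gives \eqref{alphadot}.

Next let $R=P^2-qP^2q$, which has finite rank. Then
\[
F=E-\ev{(g\rho+s^{-1}R)_1}+\frac g2\int\rho^2,
\]
and a direct computation gives
\[
\fD(g\rho+s^{-1}R)=g\partial_s\rho-s^{-2}R-igs^{-2}q[\rho,P^2]q .
\]
Together with \eqref{pc}, this shows that the left side of \eqref{Fdot} is at most $F(1)+\int_1^s\mathcal R\,ds'$, where
\[
\mathcal R=\frac{ig}{s^2}\ev{\eta,[\rho,P^2]_1\eta}-g\Big\langle\int\partial_s\rho\,d\nu\Big\rangle+\frac{2g}{s^2}\Im\ev{\nu R_1}.
\]
The first term is $O(s^{-3/2}(\alpha+D))$. In the other two, insert \eqref{rhodot} and $R_1\Psi=aP^2w+(P^2w,\eta)w$. The contributions containing $|a|^2$ cancel. What is left is
\[
\frac{2g}{s^2}\Im\int d\by\Big[a\int\overline\eta\,P^2w\,d\nu+(P^2w,\eta)\int(\overline a\rho+\overline\eta w)\,d\nu-\|\eta\|_2^2\int\overline wP^2w\,d\nu\Big].
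\]
By \eqref{dual}, the bracket is bounded by $C\|w\|_{H^4}^3\|\Psi\|_2\|\nu\|_-\|\eta\|_+$. Lemma \ref{lem:sob} and the Cauchy--Schwarz inequality give \eqref{Fdot}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:upper}}

We prove a little more. There is $c>0$ such that
\begin{gather}
\alpha+D\lesssim h_s\qquad\text{for all }s\ge1,\label{apr1}\\
Y\lesssim h_s\quad\text{and}\quad F(s)+\int_1^sD\,\frac{ds'}{s'}\le Cs^{-1/4}h_s\qquad\text{if }h_s\le c.\label{apr2}
\end{gather}
Since $\mathcal N_N(t)=N\alpha(1+t)$, the theorem is contained in \eqref{apr1}.

\begin{proof}
At $s=1$, \eqref{data} gives $\widetilde Y\le\alpha+D\lesssim1/N$. Lemma \ref{lem:point} with $\ell=1$ gives $X_1\lesssim1/N$. By \eqref{VY} and \eqref{Bbound}, $|F(1)|\lesssim1/N$.

Let $\ell=\eps s^{-1/2}$ and consider the times with $h_s\le\eps^2$. By \eqref{alphadot} and \eqref{Bbound},
\[
s\partial_s\alpha\le\tfrac18\alpha+C(D+X_\ell),
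\]
with $C$ independent of $\eps$. In view of \eqref{coer}, we can fix $\eps$ so small that
\[
s\partial_s\alpha\le\tfrac14\alpha+Cm(s)h_s,\qquad m(s):=1+\sup_{1\le s'\le s}\frac{F(s')_+}{h_{s'}}.
\]
The source $h_s$ grows like $s^{1/2}$, faster than the homogeneous solution $s^{1/4}$. Hence $\alpha\lesssim mh_s$, and then $D+X_\ell\lesssim mh_s$ by \eqref{coer}. Now \eqref{Fdot} gives
\[
m(s)\le C+C\int_1^sm(s')\,s'^{-5/4}ds'.
\]
So $m$ is bounded, uniformly in $N$ and $s$. This proves \eqref{apr1} for $h_s\le c:=\eps^2$. The bounds \eqref{apr2} follow from \eqref{Ybound} and \eqref{Fdot}. For $h_s>c$ it suffices to note that $\alpha\le1$ and, by \eqref{pc}, $D\lesssim1$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:density}}

\begin{proof}
Let $Z=N^{-1}\sum_j\chi(y_j)-\int\chi\rho_s$. We must bound $\|Z\Psi_s\|$. At $s=1$ it is $O(\|\chi\|_\infty N^{-1/2})$ by \eqref{av2}. The continuity equations for \eqref{w} and \eqref{Psi} give
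\[
\partial_s\|Z\Psi_s\|^2=4s^{-2}\Im\ev{Z\Psi_s,\av(A)\Psi_s},\qquad A=\chi'\partial-(w,\chi'w').
\]
By \eqref{av2} and \eqref{apr1}, $\|\av(A)\Psi_s\|\lesssim\|\chi'\|_\infty(sh_s)^{1/2}$. Thus $\partial_s\|Z\Psi_s\|\lesssim\|\chi'\|_\infty s^{-5/4}N^{-1/2}$, which is integrable.
\end{proof}

\section{Many-body Bogoliubov dynamics}\label{sec:bog}

Fix a sequence $t_N$ as in Theorem \ref{thm:law}, and put
\[
\lambda=\sqrt{1+t_N}\to\infty,\qquad h=\lambda/N\to0,\qquad s=\tau\lambda^2,\quad 0<\tau\le1 .
\]
Then $h_s=\sqrt\tau\,h$. In this section $o(1)$ refers to $N\to\infty$, and $I$ is a compact interval. Unless stated otherwise, constants may depend on $I$, on a test function $\chi\in\mathcal C$, and on a positive lower bound for $\tau$.

The excitation fields at time $s$ are
\[
b(f)=\frac1{\sqrt N}\sum_j(\kb w{qf})_j,\qquad\Phi(f)=b(f)+b(f)^*.
\]
They satisfy
\begin{equation}\label{bb}
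\|b(f)\Xi\|\le\sqrt N\,\|(f,\eta)\|,\qquad0\le\|qf\|_2^2-[b(f),b(f)^*]\le\frac{2\|f\|_2^2}N\sum_jq_j .
\end{equation}
For $y\in\R$, let $\chi^y(x)=\lambda^{1/2}\chi(\lambda(x-y))$. Define the phase $e_s(y)=e^{-ig\rho_\infty(y)\log s}w_\infty(y)/|w_\infty(y)|$, with $e_s(y)=1$ where $w_\infty(y)=0$. Proposition \ref{prop:DZ} and Lemma \ref{lem:sob} give, uniformly in $x$ and $y$,
\begin{equation}\label{freeze}
\big|w_s(x)-\sqrt{\rho_\infty(y)}\,e_s(y)\big|\le o(1)\,(1+\lambda|x-y|).
\end{equation}
The local fields at $y$ are
\[
b_y=b\big(e_s(y)\chi^y\big),\qquad\Phi_y^\vartheta=\Phi\big(e^{i\vartheta}e_s(y)\chi^y\big).
\]
Let $v_y(\vartheta)$ be the right side of \eqref{var} with $r=g\rho_\infty(y)$.

\subsection{Gaussian limit of the local fields}

\begin{proposition}\label{prop:clt}
For all $\chi\in\mathcal C$, $\tau\in(0,1]$ and $c,\vartheta\in\R$,
\[
\int_I\Big|\ev{\Psi_s,e^{ic\Phi_y^\vartheta}\Psi_s}-e^{-c^2v_y(\vartheta)/2}\Big|\,dy\to0 .
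\]
\end{proposition}

The errors in the proof will be measured by a local energy. In this subsection $\ell=1/\lambda$. Let $\omega(x)=1+\lambda(1+\lambda|x-y|)^{-2}$, and define the quadratic forms
\begin{gather*}
T_y(\Xi)=\|\omega(y_1)^{1/2}\eta\|^2+\ell^2\|\omega(y_1)^{1/2}\partial_1\eta\|^2,\\
\cE_y(\Xi)=h\|\Xi\|^2+T_y(\Xi)+Y+\int\omega(x)\ev{q_1q_2U^x(y_1)U^x(y_2)q_1q_2}\,dx .
\end{gather*}
We have $\int_I\omega\,dy\lesssim1$. Hence \eqref{apr1}, \eqref{apr2} and Lemma \ref{lem:cell}, applied to $Y_{2\ell}$ with $\eps=\sqrt\tau/4$, give
\begin{equation}\label{Eav}
\int_I\cE_y(\Psi_s)\,dy\lesssim h .
\end{equation}
Since $U*\omega\lesssim\omega$ and $\int\omega\rho\lesssim1$, Lemma \ref{lem:point} gives
\begin{equation}\label{Xloc}
\int\omega(x)\ev{\nu_\ell(x)^2+\ell^2\nu_\ell'(x)^2}\,dx\lesssim\cE_y(\Xi).
\end{equation}
Moreover, by \eqref{bb} and $\cE_y\ge h$,
\begin{equation}\label{small}
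\int\frac{|\zeta|^2}\omega=o(\lambda^{-1})\quad\Longrightarrow\quad|\ev{\Phi(\zeta)}|\le o(1)\,h^{-1}\cE_y(\Xi).
\end{equation}

By a \emph{packet} we mean a function $f=e_s(y)\ff^y$, where $\hat\ff$ ranges over a bounded subset of $C_c^\infty(\R\setminus\{0\})$. Its frequencies are of order $\lambda$, so $(w,f)=O(\lambda^{-3})$ by Lemma \ref{lem:sob}. Consequently,
\begin{equation}\label{packet}
|qf|+\ell|(qf)'|\lesssim\lambda^{-1/2}\omega,\qquad\int\omega^{-1}\big(|qf|^2+\ell^2|(qf)'|^2\big)\lesssim\lambda^{-1}.
\end{equation}

\begin{lemma}\label{lem:rot}
For every packet $f$ and $|\theta|\le1$, we have $\cE_y(e^{i\theta\Phi(f)}\Xi)\lesssim\cE_y(\Xi)$ and $\|q_1e^{i\theta\Phi(f)}\Xi\|^2\lesssim\alpha+1/N$.
\end{lemma}

\begin{proof}
We have $e^{i\theta\Phi(f)}=\mathsf u^{\otimes N}$, where $\mathsf u=\exp\big(i\theta N^{-1/2}(\kb{qf}w+\kb w{qf})\big)$. By Duhamel's formula,
\[
q\mathsf u-q=N^{-1/2}\kb{qf}{\tilde f}\qquad\text{for some }\tilde f\text{ with }\|\tilde f\|_2\le1 .
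\]
This gives the second claim. By \eqref{packet} and $\omega\le2\lambda$, it also gives $T_y(\mathsf u^{\otimes N}\Xi)\lesssim T_y(\Xi)+\lambda/N$.

The two-body part of $\cE_y$ is $\ev{q_1q_2Kq_1q_2}$, with a symmetric kernel $K\ge0$ such that $\int K(y_1,y_2)\,dy_2\lesssim\omega(y_1)$. Write
\[
(q\mathsf u)_1(q\mathsf u)_2=q_1q_2+q_1(q\mathsf u-q)_2+(q\mathsf u-q)_1(q\mathsf u)_2 .
\]
Since $N^{-1}\|qf\|_\infty^2\lesssim h$, the last two terms contribute at most $ChT_y(\Xi)$ and $ChT_y(\mathsf u^{\otimes N}\Xi)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:clt}]
We absorb $c$ into $\chi$ and fix $0<\tau_0<\tau$. Let $\ff_{\tau'}$ solve \eqref{symp} with $r=g\rho_\infty(y)$ and $\ff_\tau=e^{i\vartheta}\chi$. In this proof $s=\tau'\lambda^2$ with $\tau'\in[\tau_0,\tau]$. The functions $f=e_s(y)\ff_{\tau'}^y$ are packets, uniformly in $y$ and $\tau'$. Write $\Phi=\Phi(f)$ and $b=b(f)$.

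\emph{Step 1: the field is almost conserved.} Let $\mathcal G=s(\partial_s\Phi+i[H(s),\Phi])$. We claim that for all symmetric $\Xi\in H^1$,
\begin{equation}\label{G}
|\ev{\Xi,\mathcal G\Xi}|\le o(1)\,h^{-1}\cE_y(\Xi).
\end{equation}
We apply \eqref{heis} to $A=\kb w{qf}$. Here $s\,\fD A=\kb w{q\zeta_0}$, with $\zeta_0=s\partial_sf+is^{-1}P^2f+ig\rho f$. Inserting $\Xi=wa+\eta$, we also find
\begin{align*}
\ev{[\nu,A_1]}={}&-\Big\langle\int\overline{qf}\,w\,d\nu\Big\rangle+\int d\by\,(f,\eta)\int(\overline a\rho+\overline\eta w)\,d\nu\\
&-\int d\by\,\overline a\int\overline{qf}\,\eta\,d\nu+\int d\by\,\|\eta\|_2^2\int\overline{qf}\,w\,d\nu .
\end{align*}
The last three terms are $O(\lambda^{-1/2}\cE_y)$. For the two in the second line this follows from the identity in \eqref{dual}, from \eqref{Xloc} and \eqref{packet}, and from the Cauchy--Schwarz inequality. For the remaining one we use the following bounds in $L^2(d\by)$:
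\[
\|(f,\eta)\|^2\lesssim\lambda^{-1}T_y,\qquad\Big\|a\int\rho\,d\nu\Big\|^2\lesssim X_\ell\lesssim\cE_y,\qquad\Big\|\int\overline\eta w\,d\nu\Big\|^2\lesssim\widetilde Y+\alpha\lesssim\cE_y .
\]
The last of these holds because $\mu$ is a probability measure.

The first term equals $-\ev{G(y_1)}$, where $G=\overline{qf}w-\int\overline{qf}w\rho$. Since $pGp=0$,
\[
\sqrt N\ev{G(y_1)}=\ev{b(\rho\,qf)+b(w^2\overline{qf})^*}+\sqrt N\ev{\eta,G(y_1)\eta},
\]
and $|G|\lesssim\lambda^{-1/2}\omega$. Adding the complex conjugate, we obtain
\[
\ev{\mathcal G}=\ev{\Phi(\zeta)}+O(h^{-1/2}\cE_y),\qquad\zeta=\zeta_0+ig(\rho\,qf-w^2\overline{qf}).
\]
Equation \eqref{symp} gives
\[
\zeta=2ig\big(\rho-\rho_\infty(y)\big)f-ig\big(w^2-\rho_\infty(y)e_s(y)^2\big)\overline f+O(\lambda^{-3}|w|).
\]
By \eqref{freeze}, $\zeta$ satisfies the hypothesis of \eqref{small}. This proves \eqref{G}.

By Duhamel's formula,
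\[
s\partial_s\ev{\Psi_s,e^{i\Phi}\Psi_s}=i\int_0^1\ev{e^{-i\theta\Phi}\Psi_s,\mathcal G\,e^{i(1-\theta)\Phi}\Psi_s}\,d\theta .
\]
We polarize \eqref{G} and use Lemma \ref{lem:rot} and \eqref{Eav}. It follows that the values of $\ev{\Psi_s,e^{i\Phi}\Psi_s}$ at $\tau'=\tau_0$ and at $\tau'=\tau$ differ by $o(1)$ in $L^1(I,dy)$.

\emph{Step 2: at time $\tau_0$ the mode is almost empty.} Let $\tau'=\tau_0$ and $\phi(\theta)=\ev{\Psi_s,e^{i\theta\Phi}\Psi_s}$. In $\phi'(\theta)=i\ev{e^{i\theta\Phi}(b+b^*)}$, commute $b^*$ to the left. By \eqref{bb} and Lemma \ref{lem:rot},
\[
\big|\phi'(\theta)+\theta\|f\|_2^2\phi(\theta)\big|\le2\|b\Psi_s\|+o(1)\qquad(0\le\theta\le1).
\]
Hence
\begin{equation}\label{vac}
\big|\phi(1)-e^{-\|\ff_{\tau_0}\|_2^2/2}\big|\le2\|b\Psi_s\|+o(1).
\end{equation}

Consider the map that sends $\zeta\in L^2(\R)$ to the function $y\mapsto\lambda^{1/2}(f,\zeta)$ in $L^2(\R)$. Its norm is at most $\sqrt3\sup_{r,k}|\hat\ff_{\tau_0}|+o(1)$. To see this, cut the $y$-axis into intervals $J$ of length $\lambda^{-1/2}$. On each $J$, freeze $r=g\rho_\infty(y)$ and restrict $\zeta$ to the tripled interval. This changes the integral kernel by at most $o(1)\lambda(1+\lambda|x-y|)^{-2}$, and so changes the norm by $o(1)$, by Schur's test. Plancherel's theorem on each piece gives the stated bound.

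By \eqref{bb}, \eqref{apr1} and Lemma \ref{lem:ode}, we conclude that
\[
\limsup_{N\to\infty}\int\|b\Psi_s\|^2dy\le C\sqrt{\tau_0},
\]
with $C$ independent of $\tau_0$. Combine this with Step 1 and \eqref{vac}, and let $\tau_0\to0$. The proposition follows from \eqref{var} and dominated convergence.
\end{proof}

\subsection{Convergence of second moments}

From now on, expectations are taken in $\Psi=\Psi_s$. For a continuous even function $m\ge0$, set
\[
A_N(m)=\frac1h\ev{\eta,m(P_1/\lambda)\eta},\qquad S_N(m)=\frac1h\Big\langle\int m(k/\lambda)|\hat\nu(k)|^2\frac{dk}{2\pi}\Big\rangle .
\]
We write $\ps G=\iint G\,dy\,dk/(2\pi)$. Inside this bracket, $n$, $u$ and $u'$ are evaluated at $r=g\rho_\infty(y)$ and $z=k^2/\tau$. The local density fluctuation is
\[
Z_y=\frac1{\sqrt N}\sum_{j=1}^N\Big(\chi^y(y_j)-\int\chi^y\rho\Big).
\]
Let $\mathcal K=L^2(dy;L^2(\R^N))$. In $\mathcal K$, the vector $Z_y\Psi$ differs from $\sqrt N(\int\chi^yd\nu)\Psi$ by $O(N^{-1/2})$. By Plancherel's theorem and \eqref{bb},
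\begin{equation}\label{planch}
\int\|b_y\Psi\|^2dy\le A_N(\hat\chi^2)\lesssim1,\qquad\|Z_y\Psi\|_{\mathcal K}=S_N(\hat\chi^2)^{1/2}+o(1).
\end{equation}

\begin{lemma}\label{lem:fatou}
For each $\tau\in(0,1]$,
\begin{equation}\label{lsc}
\liminf_{N\to\infty}A_N(m)\ge\ps{mn},\qquad\liminf_{N\to\infty}S_N(m)\ge\ps{m\rho_\infty|u|^2}.
\end{equation}
If both sequences converge to these lower bounds for $m=\hat\chi^2$, then
\begin{equation}\label{strong}
\Im\int\sqrt{\rho_\infty(y)}\,\ev{b_y\Psi,Z_y\Psi}\,dy\to\frac12\ps{\hat\chi^2\rho_\infty\Re(\overline uu')},\qquad\int|\ev{b_y}|^2dy\to0 .
\end{equation}
\end{lemma}

\begin{proof}
By approximation from below, it suffices to prove \eqref{lsc} for $m=\hat\chi^2$. Let $\Pi_N^\vartheta(dy,d\xi)$ be the measure on $I\times\R$ given by $dy$ times the spectral measure of $\Phi_y^\vartheta$ in $\Psi$. By Proposition \ref{prop:clt} and L\'evy's theorem, it converges weakly to $\Pi^\vartheta$, which is $dy$ times the centered Gaussian of variance $v_y(\vartheta)$. By \eqref{bb},
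\begin{equation}\label{number}
4\|b_y\Psi\|^2=\ev{(\Phi_y^\vartheta)^2}+\ev{(\Phi_y^{\vartheta+\pi/2})^2}-2\|\chi\|_2^2+o(1).
\end{equation}
So the second moments of $\Pi_N^\vartheta$ are bounded. By Fatou's lemma and \eqref{ids},
\begin{equation}\label{lscI}
\liminf_{N\to\infty}\int_I\|b_y\Psi\|^2dy\ge\ps{1_I\hat\chi^2n}.
\end{equation}
Letting $I\uparrow\R$ proves the first bound in \eqref{lsc}.

For the second, note that
\[
Z_y=\Phi(\chi^yw)+\frac1{\sqrt N}\sum_jq_j\Big(\chi^y(y_j)-\int\chi^y\rho\Big)q_j .
\]
By \eqref{freeze}, \eqref{small} and $|\chi^y|\lesssim\lambda^{-1/2}\omega$, the form of $Z_y-\sqrt{\rho_\infty(y)}\,\Phi_y^0$ is bounded by $o(1)h^{-1}\cE_y$. Fix $0<\eps\le1$ and let $\Theta_y=\eps^{-1}\sin(\eps\Phi_y^0)\Psi$. Lemma \ref{lem:rot} and \eqref{Eav} show that
\[
\int_I\big|\ev{(Z_y-\sqrt{\rho_\infty}\,\Phi_y^0)\Psi,\Theta_y}\big|\,dy\to0 .
\]
With $G_\eps(\xi)=\xi^2-(\xi-\eps^{-1}\sin\eps\xi)^2$, it follows that
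\begin{equation}\label{pyth}
\|Z_y\Psi\|_{\mathcal K}^2=\|Z_y\Psi-1_I\sqrt{\rho_\infty}\,\Theta_y\|_{\mathcal K}^2+\int\rho_\infty G_\eps\,d\Pi_N^0+o(1).
\end{equation}
Since $G_\eps$ grows at most linearly, the last integral converges to $\int\rho_\infty G_\eps\,d\Pi^0$. This tends to $\ps{\hat\chi^2\rho_\infty|u|^2}$ as $\eps\to0$ and then $I\uparrow\R$. The second bound in \eqref{lsc} follows.

Now assume convergence to the lower bounds. Since \eqref{lscI} holds for every interval, \eqref{planch} forces it to be an equality, with a limit in place of the lower limit. It also forces $\limsup_N\int_{\R\setminus I}\|b_y\Psi\|^2dy\to0$ as $I\uparrow\R$. By \eqref{number} and Fatou's lemma, the second moment of each $\Pi_N^\vartheta$ converges to that of $\Pi^\vartheta$. Hence $\Pi_N^\vartheta\to\Pi^\vartheta$ against all continuous functions of at most quadratic growth. In particular,
\begin{equation}\label{trunc}
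\lim_{\eps\to0}\lim_{N\to\infty}\int_I\big\|\big(\Phi_y^\vartheta-\eps^{-1}\sin(\eps\Phi_y^\vartheta)\big)\Psi\big\|^2dy=0 .
\end{equation}

By \eqref{pyth} and \eqref{trunc}, we may replace $Z_y\Psi$ by $1_I\sqrt{\rho_\infty}\,\Phi_y^0\Psi$ in \eqref{strong}. The error vanishes as $N\to\infty$ and then $I\uparrow\R$. Since $2b_y=\Phi_y^0+i\Phi_y^{\pi/2}$,
\[
4\Im\ev{b_y\Psi,\Phi_y^0\Psi}=\ev{(\Phi_y^{-\pi/4})^2}-\ev{(\Phi_y^{\pi/4})^2}.
\]
Also $v_y(-\frac\pi4)-v_y(\frac\pi4)=2\int\hat\chi^2\Re(\overline uu')\,dk/(2\pi)$. This proves the first limit in \eqref{strong}. For the second, Proposition \ref{prop:clt} gives $\ev{\sin(\eps\Phi_y^\vartheta)}\to0$ in $L^2(I)$. We conclude with \eqref{trunc} and the bound on the tails.
\end{proof}

The energy inequality shows that nothing is lost in \eqref{lsc}.

\begin{lemma}\label{lem:nodefect}
For each $\tau\in(0,1]$,
\begin{align*}
A_N(m)&\to\ps{mn}&&\text{if }0\le m(k)\lesssim k^2,\\
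S_N(m)&\to\ps{m\rho_\infty|u|^2}&&\text{if }0\le m(k)\lesssim(1+k^2)^{-1}.
\end{align*}
\end{lemma}

\begin{proof}
We have $D/h=A_N(z)$, where $z=k^2/\tau$. By \eqref{lsc} and \eqref{apr1}, $\ps{zn}<\infty$. Apply \eqref{lsc} at all times $\tau'\in(0,\tau)$, and use Fatou's lemma in \eqref{apr2}. After the substitution $z'=k^2/\tau'$, the third identity in \eqref{ids} gives
\begin{equation}\label{Fup}
\limsup_{N\to\infty}\frac Fh\le-\ps{\textstyle\int_z^\infty n}=\ps{zn}-\frac g2\ps{\rho_\infty(1-|u|^2)}.
\end{equation}

For a matching lower bound, take $\ell=\eps s^{-1/2}$ with $\eps\le\eps_0$, and put $m_\eps=(1+\eps^2z)^{-1}$. Then $X_\ell=hS_N(m_\eps)$. Since $\int\rho_\infty=1$, we also have $(2\ell N)^{-1}=h\ps{m_\eps\rho_\infty}$. By \eqref{coer}, \eqref{apr1} and \eqref{apr2}, $X_\ell\le Ch/\eps$ for large $N$. Thus \eqref{sharp} gives
\[
\frac Fh\ge A_N(z)+\frac g2\big(S_N(m_\eps)-\ps{m_\eps\rho_\infty}\big)-C\sqrt\eps-o(1),
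\]
with $C$ independent of $\eps$. Compare this with \eqref{Fup}, using $|u|\le1$ and $m_\eps\le1$. We obtain
\[
\limsup_{N\to\infty}\Big\{\big(A_N(z)-\ps{zn}\big)+\frac g2\big(S_N(m_\eps)-\ps{m_\eps\rho_\infty|u|^2}\big)\Big\}\le C\sqrt\eps .
\]
Each of the two differences has a nonnegative lower limit, by \eqref{lsc}. So each has upper limit at most $C\sqrt\eps$.

If $m\le C_1z$, apply \eqref{lsc} to $C_1z-m$. This gives $\limsup_NA_N(m)\le\ps{mn}+CC_1\sqrt\eps$. If $m\lesssim(1+k^2)^{-1}$, then $m\le C_1m_\eps$ with $C_1$ independent of $\eps$, and the same argument applies to $S_N$. Let $\eps\to0$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:law}}

\begin{proof}
At $\tau=1$ we have $\mathcal N_N(t_N)/\lambda=\alpha/h=A_N(1)$ and $\fd=\ps n$. Hence \eqref{lsc} gives $\liminf_N\alpha/h\ge\fd$. In particular, $\fd<\infty$ by \eqref{apr1}. Also $\fd>0$, by Lemma \ref{lem:ode} and $\int\rho_\infty=1$.

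Lemma \ref{lem:nodefect} does not cover $m=1$, because excitations might accumulate at frequencies $o(\lambda)$. We exclude this by integrating \eqref{alphadot}.

Fix $\tau_0,\sigma\in(0,1)$. Choose $\chi\in\mathcal C$ with $0\le\hat\chi\le1$ and $\hat\chi=1$ for $\sigma\le|k|\le1/\sigma$. For $\tau\in[\tau_0,1]$, split $B=B_1+B_2$ according to
\[
\nu=\hat\chi^2(P/\lambda)\nu+(1-\hat\chi^2)(P/\lambda)\nu .
\]
By the duality \eqref{dual} with $\ell=1/\lambda$, by \eqref{apr1} and by Lemma \ref{lem:nodefect},
\[
\limsup_{N\to\infty}\frac{|B_2|}h\lesssim\lim_{N\to\infty}S_N\Big(\frac{(1-\hat\chi^2)^2}{1+k^2}\Big)^{1/2}\lesssim\sqrt\sigma,
\]
with constants independent of $\chi$ and $\tau$. For the main part we have
\[
B_1=\lambda\int dy\int d\by\;\overline{(\chi^yw,\eta)}\;a\int\chi^y\,d\nu=h\int\ev{b(\chi^yw)\Psi,Z_y\Psi}\,dy+o(h).
\]
In the second step we replaced $\sqrt N\int\chi^yd\nu$ by $Z_y$ and then used the symmetry of $Z_y\Psi$. By \eqref{bb}, \eqref{freeze} and Schur's test, $b(\chi^yw)\Psi-\sqrt{\rho_\infty(y)}\,b_y\Psi\to0$ in $\mathcal K$. Lemma \ref{lem:nodefect} allows us to use \eqref{strong}. With the second identity in \eqref{ids}, it gives
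\[
\frac{2g}h\Im B_1\to\ps{\hat\chi^2\,r\Re(\overline uu')}=\tau\partial_\tau\ps{\hat\chi^2n}.
\]

Now integrate $\tau\partial_\tau\alpha=2g\Im B$ over $[\tau_0,1]$. On this interval $|B|\lesssim h$, by \eqref{Bbound}, \eqref{coer}, \eqref{apr1} and \eqref{apr2}. So the reverse Fatou lemma applies, and
\[
\limsup_{N\to\infty}\frac{\alpha(\lambda^2)}h\le C\sqrt{\tau_0}+\fd+C\sqrt\sigma\log(1/\tau_0),
\]
with $C$ independent of $\tau_0$ and $\sigma$. Letting $\sigma\to0$ and then $\tau_0\to0$ proves the first limit in the theorem.

For the second limit take $\tau=1$. Let $\Gamma$ be the one-particle density matrix of $\Psi_s$, which is unitarily equivalent to $\gamma_{N,t_N}$. Put $\beta=q\Gamma w=\int d\by\,\overline a\,\eta$. Then
\[
\frac1h\|\hat\chi(P/\lambda)\beta\|_2^2=\int|\ev{b_y}|^2dy\to0
\]
by \eqref{strong}. By the Cauchy--Schwarz inequality and the convergence of $A_N(1)$ and $A_N(\hat\chi^2)$,
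\[
\frac1h\big(\beta,(1-\hat\chi^2)(P/\lambda)\beta\big)\le A_N(1-\hat\chi^2)\to\ps{(1-\hat\chi^2)n}.
\]
The right side tends to zero with $\sigma$, so $\|\beta\|_2^2=o(h)$. With respect to $p$ and $q$, the diagonal blocks of $\Gamma$ are $1-\alpha$ and $q\Gamma q\le\alpha$. Therefore
\[
1-\alpha\le\|\Gamma\|_{\rm op}\le1-\alpha+\frac{\|\beta\|_2^2}{1-2\alpha}=1-\alpha+o(h).\qedhere
\]
\end{proof}

\subsection{Proof of Corollary \ref{cor}}

\begin{proof}
Suppose that \eqref{macro} fails. Then there are $\kappa_j\to0$ and increasing $N_j$, with $\kappa_jN_j^2\to\infty$, along which the absolute value in \eqref{macro} stays away from zero. This contradicts Theorem \ref{thm:law}, applied with $t_{N_j}=\kappa_jN_j^2$ and $t_N=N$ for all other $N$.

Since $\Tr\big|\gamma_{N,t}-\kb{\varphi_t}{\varphi_t}\big|\le(8\mathcal N_N(t)/N)^{1/2}$, Theorem \ref{thm:upper} shows that (i) implies (ii). Clearly (ii) implies (iii). Finally, suppose that $T_N\ge cN^2$ along a subsequence, with $c>0$. By \eqref{macro}, there is $\kappa\in(0,c)$ such that $\|\gamma_{N,\kappa N^2}\|_{\rm op}\le1-\frac12\fd\sqrt\kappa$ for all large $N$. Hence (iii) fails.
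\end{proof}

\begin{thebibliography}{99}

\bibitem{AGT} R. Adami, F. Golse, A. Teta, Rigorous derivation of the cubic NLS in dimension one. J. Stat. Phys. 127, 1193--1220, 2007.

\bibitem{AB} Z. Ammari, S. Breteaux, Propagation of chaos for many-boson systems in one dimension with a point pair-interaction. Asymptot. Anal. 76, 123--170, 2012.

\bibitem{BV} V. Banica, L. Vega, Scattering for 1D cubic NLS and singular vortex dynamics. J. Eur. Math. Soc. 14, 209--253, 2012.

\bibitem{BKS} G. Ben Arous, K. Kirkpatrick, B. Schlein, A central limit theorem in many-body quantum dynamics. Commun. Math. Phys. 321, 371--417, 2013.

\bibitem{BBM} N. Benedikter, C. Boccato, U. Morellini, Norm approximation with linear growth of error for bosonic dynamics in the mean-field regime. arXiv:2611.23493.

\bibitem{Bog} N. Bogoliubov, On the theory of superfluidity. J. Phys. USSR 11, 23--32, 1947.

\bibitem{CLS} J. Chong, J. Lee, Z. Sun, Quantitative derivation of the two-component Gross--Pitaevskii equation in the hard-core limit with uniform-in-time convergence rate. arXiv:2501.18787.

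\bibitem{DZ} P. Deift, X. Zhou, Long-time asymptotics for solutions of the NLS equation with initial data in a weighted Sobolev space. Commun. Pure Appl. Math. 56, 1029--1077, 2003. Theorem numbering as in arXiv:math/0206222.

\bibitem{DL} C. Dietze, J. Lee, Uniform in time convergence to Bose--Einstein condensation for a weakly interacting Bose gas with an external potential. In: Quantum Mathematics II, 267--311, Springer, 2023.

\bibitem{GV} J. Ginibre, G. Velo, The classical field limit of scattering theory for non-relativistic many-boson systems I, II. Commun. Math. Phys. 66, 37--76, and 68, 45--68, 1979.

\bibitem{GP} F. Golse, T. Paul, Mean-field and classical limit for the $N$-body quantum dynamics with Coulomb interaction. Commun. Pure Appl. Math. 75, 1332--1376, 2022.

\bibitem{GM} M. Grillakis, M. Machedon, Pair excitations and the mean field approximation of interacting bosons, I. Commun. Math. Phys. 324, 601--636, 2013.

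\bibitem{JPGB} D. Juki\'c, R. Pezer, T. Gasenzer, H. Buljan, Free expansion of a Lieb--Liniger gas: asymptotic form of the wave functions. Phys. Rev. A 78, 053602, 2008.

\bibitem{LL} E. H. Lieb, W. Liniger, Exact analysis of an interacting Bose gas. I. Phys. Rev. 130, 1605--1616, 1963.

\bibitem{LY} E. H. Lieb, J. Yngvason, Ground state energy of the low density Bose gas. Phys. Rev. Lett. 80, 2504--2507, 1998.

\bibitem{NRS} P. T. Nam, S. Rademacher, A. Soffer, Dispersive estimates and long-time validity for Bogoliubov dynamics of interacting Bose gases. arXiv preprint, November 2025.

\bibitem{OS} P. \"Ohberg, L. Santos, Dynamical transition from a quasi-one-dimensional Bose--Einstein condensate to a Tonks--Girardeau gas. Phys. Rev. Lett. 89, 240402, 2002.

\bibitem{NIST} F. W. J. Olver et al. (eds.), NIST Handbook of Mathematical Functions. Cambridge University Press, 2010.

\bibitem{Pickl} P. Pickl, A simple derivation of mean field limits for quantum systems. Lett. Math. Phys. 97, 151--164, 2011.

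\bibitem{Ros} M. Rosenzweig, The mean-field limit of the Lieb--Liniger model. arXiv:1912.07585.

\bibitem{Ser} S. Serfaty, Mean field limit for Coulomb-type flows. Duke Math. J. 169, 2887--2935, 2020.

\end{thebibliography}
\end{document}
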